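\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Dimension-free regularisation by noise]{Dimension-free regularisation by noise and the Euler--Maruyama scheme with measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stochastic equations with a bounded Borel drift and a Lipschitz, uniformly elliptic diffusion coefficient are shown to satisfy a pointwise monotonicity inequality whose constants do not depend on the dimension. It follows that the mean square error of the Euler--Maruyama scheme with $n$ steps in $\R^d$ is of order at most $d/n$, up to a power of $\log n$. This is the classical bound for Lipschitz drift, and it is optimal in both $n$ and $d$. For additive noise the number of steps needed is of order $\sqrt d$, while a randomised scheme has rate almost $1/2$ uniformly in the dimension. The same inequality extends Veretennikov's theorem to stochastic evolution equations with multiplicative noise, and Milstein's convergence theorem for one-step methods to measurable drifts.
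\end{abstract}
\maketitle

\section{Introduction and main results}

Let $W$ be a $d$-dimensional Wiener process on a stochastic basis $(\Omega,\cF,(\cF_t),\bP)$ with the usual conditions. Our subject is the equation
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad X_0=x_0\in\R^d,\quad t\in[0,1],
\end{equation}
together with its Euler--Maruyama scheme
\begin{equation}\label{eq:euler}
dX^n_t=b(X^n_{\kappa_n(t)})\,dt+\sigma(X^n_{\kappa_n(t)})\,dW_t,\qquad X^n_0=x_0,\quad \kappa_n(t)=\lfloor nt\rfloor/n .
\end{equation}
Write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_2$ for the Euclidean, operator and Hilbert--Schmidt norms. We suppose that $b$ is Borel and that, for some $K\ge1$,
\begin{equation}\label{eq:ass}
|b|\le K,\qquad K^{-1}|z|\le|\sigma(x)^*z|\le K|z|,\qquad \|\sigma(x)-\sigma(y)\|_2\le K|x-y|.
\end{equation}
Then \eqref{eq:sde} is strongly well posed by the theorems of Zvonkin and Veretennikov \cite{Zv,Ve}, and the scheme converges by a theorem of Gy\"ongy and Krylov \cite{GK}.

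When $b$ is Lipschitz, It\^o's formula for the squared distance gives a mean square error of order $d/n$, and the same stability argument works in a Hilbert space. For irregular $b$ the noise has to replace the Lipschitz condition. This has been studied in two directions.
\begin{enumerate}
\item[(A)] \emph{Rates in a fixed dimension.} For additive noise, Dareiotis and Gerencs\'er \cite{DG} proved the rate $1/2-\eps$ for Dini continuous $b$, and for bounded measurable $b$ if $d=1$; see also \cite{BDG}. Bounded measurable drifts in all dimensions, with $\sigma\in C^2$, are treated in \cite{DGL}. In \cite{LL} Lipschitz $\sigma$ and integrable drifts are allowed, and only a logarithm is lost. The constants depend on $d$ in an unspecified way, so these results leave open whether irregular drifts bring a curse of dimensionality.
\item[(B)] \emph{Uniqueness in infinite dimensions.} For additive noise, H\"older drifts are treated in \cite{DF,ABGS}, and bounded measurable drifts, for almost every initial point, in \cite{DFPR}; see also \cite{Us} for a Wiener space approach. These works rest on Gaussian analysis. For multiplicative noise the closest result is that of Wang \cite{Wa}, with a Dini continuous drift and a twice differentiable $\sigma$. For scalar heat equations whose drift acts by composition, see \cite{BGP,DHL}.
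\end{enumerate}
We show that under \eqref{eq:ass} the Lipschitz argument itself survives, with dimension-free constants, once the squared distance is replaced by a comparable function. This has consequences in both directions.
\begin{itemize}
\item In (A), the irregularity of the drift costs only logarithms of $n$, and nothing in $d$ (Theorem \ref{thm:euler}). This comes from a convergence criterion for arbitrary one-step methods (Theorem \ref{thm:milstein}).
\item In (B), bounded measurable drift and Lipschitz multiplicative noise can be allowed together (Theorem \ref{thm:wp}).
\end{itemize}

\begin{theorem}\label{thm:euler}
Assume \eqref{eq:ass}. There is a constant $N$, depending only on $K$, such that the following holds.
\begin{enumerate}
\item[(a)] For all $d,n\ge1$,
\[
\sup_{t\in[0,1]}\E|X_t-X^n_t|^2\le N\,\frac dn\,(1+\log n)^6 .
\]
\item[(b)] If $\sigma=I$ and $n\ge\sqrt d$, then
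\[
\sup_{t\in[0,1]}\E|X_t-X^n_t|^2\le N\,\frac{\sqrt d}{n}\Big(1+\log\frac n{\sqrt d}\Big)^4 .
\]
\item[(c)] Let $\sigma=I$, $x_0=0$, $d\ge5$ and $n\ge1$. There is a Borel drift with $|b|\le1$ for which $\E|X_1-X^n_1|\ge\frac1{100}\min\{1,\sqrt d/n\}$.
\end{enumerate}
\end{theorem}

Thus, for additive noise and $d\ge5$, the worst-case error tends to zero if and only if $n/\sqrt d\to\infty$.

For the remaining results, let $H$ be a separable Hilbert space, of finite or infinite dimension, and let $W$ be a cylindrical Wiener process on a separable Hilbert space $\mathcal E$. Let $\Lambda$ be self-adjoint on $H$, with an orthonormal eigenbasis $(e_j)$ and eigenvalues $\lambda_j\ge0$ such that $\sum_j(1+\lambda_j)^{-\vartheta}<\infty$ for some $\vartheta<1$. This summability serves only to make solutions continuous in $H$, and it enters none of the constants. Put $S_t=\exp(-t\Lambda)$ and consider
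\begin{equation}\label{eq:spde}
dX_t=\big(-\Lambda X_t+b(t,X_t)\big)\,dt+\sigma(X_t)\,dW_t,\qquad t\in[0,1].
\end{equation}
Here $b:[0,1]\times H\to H$ is Borel and $\sigma(x):\mathcal E\to H$ is a bounded operator. We fix $\gamma\in[0,1/2)$, set $B=(1+\Lambda)^{-\gamma}$, and assume
\begin{equation}\label{eq:assH}
|b|\le K,\qquad K^{-1}|z|\le|\sigma(x)^*z|\le K|z|,\qquad \|B(\sigma(x)-\sigma(y))\|_2\le K|x-y| .
\end{equation}
A solution is a continuous adapted mild solution. Equation \eqref{eq:sde} is the case $H=\R^d$, $\Lambda=0$, $\gamma=0$.

\begin{theorem}\label{thm:wp}
Assume \eqref{eq:assH}. For each square integrable $\cF_0$-measurable initial value, \eqref{eq:spde} has a strong solution, and it is pathwise unique. Any two solutions satisfy
\[
\sup_{t\in[0,1]}\E|B(X_t-X_t')|^2+\E\int_0^1|X_t-X'_t|^2\,dt\le N\,\E|B(X_0-X_0')|^2
\]
with $N=N(K,\gamma)$.
\end{theorem}

For $h\in(0,1]$ put $\ell(h)=1+\log(1/h)$, $t_k=kh$, $k_*=\lfloor1/h\rfloor$ and $\E_k=\E(\,\cdot\,|\cF_{t_k})$. Let $\Phi_k(Y)$ be the value at time $t_{k+1}$ of the solution of \eqref{eq:spde} that starts from $Y$ at time $t_k$.

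\begin{theorem}\label{thm:milstein}
Assume \eqref{eq:assH} with $\gamma=0$. Let $Y_0,\dots,Y_{k_*}$ be square integrable, with $Y_k$ measurable with respect to $\cF_{t_k}$. Suppose that, for some $\delta\ge\sqrt h$, the local errors $\xi_k=Y_{k+1}-\Phi_k(Y_k)$ satisfy
\begin{equation}\label{eq:local}
|\E_k\xi_k|\le\delta h,\qquad \E_k|\xi_k|^2\le\delta^2h\qquad\text{a.s.}
\end{equation}
Then, with $N=N(K)$,
\[
\max_{k\le k_*}\E|X_{t_k}-Y_k|^2\le N\big(\E|X_0-Y_0|^2+\delta^2\ell(h)^2\big).
\]
\end{theorem}

For Lipschitz coefficients, and without the logarithm, this is Milstein's fundamental theorem of mean square convergence \cite{Mi}. As an application, let $\sigma$ be constant and $h=1/n$. Let $\theta_0,\theta_1,\dots$ be independent, uniform on $[0,h]$, and independent of $(X_0,W)$. Define $Y_0=X_0$ and
\begin{equation}\label{eq:rand}
\begin{gathered}
O_k(s)=S_sY_k+\int_0^sS_{s-r}\,\sigma\,dW_{t_k+r},\\
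Y_{k+1}=O_k(h)+hS_{h-\theta_k}b\big(t_k+\theta_k,O_k(\theta_k)\big).
\end{gathered}
\end{equation}
This is an exponential Euler scheme with the drift randomised as in \cite{KW}.

\begin{corollary}\label{cor:rand}
If \eqref{eq:assH} holds and $\sigma$ is constant, then \eqref{eq:rand} satisfies
\[
\max_{k\le n}\E|X_{k/n}-Y_k|^2\le N(K)\,n^{-1}(1+\log n)^2 .
\]
\end{corollary}

\begin{remark}
The order $d/n$ in Theorem \ref{thm:euler}(a) is attained already for $b=0$ and $\sigma(x)=\operatorname{diag}(2+\sin x_i)$, where each coordinate contributes at least $c/n$ for large $n$; see \cite{JP}. The order $1/n$ in Corollary \ref{cor:rand} is also optimal. Indeed, take $\Lambda=0$, $\sigma=I$, $X_0=0$ and $b(x)=\cos(\omega x_2)e_1$. As $\omega\to\infty$, the integral $\int_0^1\cos(\omega W^2_s)\,ds$ tends to zero in $L_2$, while its $n$-point quadrature has second moment at least $1/(2n)$. We do not claim that the powers of the logarithms are optimal, nor that (b) is sharp in $d$ when $n\gg\sqrt d$.
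\end{remark}

\begin{remark}
Theorem \ref{thm:wp} covers systems of heat equations
\[
\partial_tX=\partial_x^2X+b(t,X)+\varsigma(X)\dot W
\]
on $(0,1)$, with Dirichlet conditions and space-time white noise. Here $\varsigma:\R^k\to\R^{k\times k}$ is bounded, Lipschitz and uniformly elliptic, and $b$ is any bounded Borel map with values in $H=L_2((0,1);\R^k)$, local or not. Since the eigenfunctions are uniformly bounded, for $\gamma\in(1/4,1/2)$ we have
\[
\|B(\sigma(x)-\sigma(y))\|_2^2=\sum_j(1+\lambda_j)^{-2\gamma}|(\varsigma(x)-\varsigma(y))^*e_j|^2\le C|x-y|^2 .
\]
\end{remark}

\begin{remark}
In Zvonkin's method, in the form given to it in \cite{FGP,DF}, one solves a Kolmogorov equation for a function $u$ and applies It\^o's formula to $|\Delta+U|^2$, where $\Delta=X-Y$ and $U=u(X)-u(Y)$. This produces the square of $\nabla u(X)-\nabla u(Y)$. Since $\nabla u$ need not be Lipschitz, one then turns to Sobolev and occupation time estimates. We use instead
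\[
|\Delta|^2+2\la\Delta,U\ra-|U|^2 ,
\]
for which that square has a favourable sign. A nonlinear Kolmogorov equation makes the irregular drift terms cancel up to a Taylor remainder of $u$. The remainder is controlled by the favourable term and a Zygmund-type bound on $\nabla u$. For Ornstein--Uhlenbeck operators, bounds of this type can be found in \cite{LR}.
\end{remark}

\section{Auxiliary results}

Throughout, \eqref{eq:assH} is in force and $\alpha=1/2-\gamma$. The letter $N$ stands for constants that depend only on $K$ and $\gamma$, and $O(c)$ for a quantity of norm at most $Nc$. For Lipschitz $b$, equation \eqref{eq:spde} has a unique solution, continuous also in mean square; the same is true if a bounded progressively measurable process is added to the drift \cite[Chapter 7]{DZ}. We denote by $Z=Z^x$ the solution with $b=0$ started at $x$, and put $P_tf(x)=\E f(Z^x_t)$.

The operator $\sigma^+=\sigma^*(\sigma\sigma^*)^{-1}$ is a right inverse of $\sigma$ of norm at most $K$. Suppose that $y$ solves \eqref{eq:spde} on $[t_k,t_{k+1}]$ with $b$ replaced by a process bounded by $K$, and that $y^0$ is the driftless solution with the same initial value. By Girsanov's theorem, every bounded functional $F$ of the path satisfies
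\begin{equation}\label{eq:girsanov}
|\E_kF(y)-\E_kF(y^0)|\le\big(\exp(K^4h)-1\big)^{1/2}\sup|F|\le N\sqrt h\,\sup|F| .
\end{equation}

Call the equation \emph{regular} if $\dim H<\infty$, $b$ is Lipschitz in $(t,x)$, and $\sigma$ is smooth with bounded derivatives of all orders. Let $\pi_m$ be the projection onto $H_m=\operatorname{span}\{e_j:j\le m\}$. The following routine lemma, proved in the appendix, reduces everything to regular equations.

\begin{lemma}\label{lem:approx}
Let $b$ be Lipschitz. There are coefficients $\sigma_m$ on $H_m$ such that $(\pi_mb,\sigma_m)$ defines a regular equation, satisfies \eqref{eq:assH} with $2K$ in place of $K$, and has the following property. If $Y$ solves \eqref{eq:spde} with an additional bounded drift $r_t$, and $Y^m$ solves the regular equation with additional drift $\pi_mr_t$ and $Y_0^m=\pi_mY_0$, then $\sup_t\E|Y^m_t-Y_t|^2\to0$.
\end{lemma}

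\subsection{Regularity of the Kolmogorov equation}

For a regular equation and bounded Borel $f$, the function $P_tf$ is a classical solution of the backward Kolmogorov equation for $t>0$. Let $J_t$ be the derivative of $Z_t^x$ in $x$. The next lemma is also proved in the appendix.

\begin{lemma}\label{lem:semigroup}
Let the equation be regular, let $t\in(0,2]$, and let $f$ be a bounded Borel function on $H$ with values in a finite-dimensional normed space. Then
\begin{align}
\E|B(J_t-S_t)z|^2&\le Nt|z|^2,\label{eq:J}\\
|\nabla P_tf(x)z|&\le N\big(P_t|f|^2(x)\big)^{1/2}\min\{t^{-1/2}|z|,\ t^{\alpha-1}|Bz|\},\label{eq:grad}\\
\|\nabla P_tf(x)-\nabla P_tf(y)\|&\le Nt^{-(1+\alpha)/2}|x-y|^\alpha\sup|f| .\label{eq:holder}
\end{align}
\end{lemma}

If $f$ is $H$-valued, we may apply \eqref{eq:grad} to each coordinate and sum the squares. This gives
\begin{equation}\label{eq:HS}
\|\nabla P_tf(x)\|_2\le Nt^{-1/2}\sup|f| .
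\end{equation}

For $\lambda\ge0$ set $T_r=\exp(-\lambda r)S_r$. For a bounded Borel function $f:[0,1]\times H\to H$, extended by zero to $t>1$, define
\[
R_\lambda f(t)=\int_0^\infty T_rP_rf(t+r)\,dr,\qquad t\ge0 .
\]
Let $\bD=\{2^{-j}:j\ge1\}$.

\begin{lemma}\label{lem:resolvent}
Let the equation be regular, let $|f|\le1$, and put $u=R_\lambda f$ and $v=\nabla u$. For every $t\ge0$ there are operator-valued functions $\psi_\tau$, $\tau\in\bD$, such that for all $x,y$,
\begin{gather}
\|v(t,x)B^{-1}\|\le N(1+\lambda)^{-\alpha},\label{eq:small}\\
v(t)=\sum_{\tau\in\bD}P_\tau\psi_\tau,\qquad\|\psi_\tau(x)\|\le N\sqrt\tau,\label{eq:decomp}\\
\big|u(t,x)-u(t,y)-\tfrac12\big(v(t,x)+v(t,y)\big)(x-y)\big|\le N|x-y|^2 .\label{eq:trap}
\end{gather}
If $f$ is continuous on $[0,1]\times H$, then so is $v$. In that case, whenever $dY=(\beta-\Lambda Y)\,dt+\sigma(Y)\,dW$ with a bounded process $\beta$,
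\begin{equation}\label{eq:ito}
du(t,Y_t)=\big((\Lambda+\lambda)u-f+v\beta_t\big)(t,Y_t)\,dt+v(t,Y_t)\sigma(Y_t)\,dW_t .
\end{equation}
\end{lemma}

\begin{proof}
Integrating the second bound in \eqref{eq:grad} gives \eqref{eq:small}. For $\tau\in(0,1]$ we have
\[
u(t)=T_\tau P_\tau u(t+\tau)+\int_0^\tau T_rP_rf(t+r)\,dr .
\]
By the first bound in \eqref{eq:grad}, it follows that
\[
v(t,x)z=T_\tau\E\big[v(t+\tau,Z^x_\tau)J_\tau z\big]+O(\sqrt\tau|z|).
\]
By \eqref{eq:small} and \eqref{eq:J}, replacing $J_\tau$ by $S_\tau$ costs another $O(\sqrt\tau|z|)$. Therefore the function $v_\tau(t):=T_\tau P_\tau[v(t+\tau)]S_\tau$ satisfies
\[
\|v(t,x)-v_\tau(t,x)\|\le N\sqrt\tau\qquad\text{for all }t\ge0,\ x\in H .
\]
Now $v_1=0$, and the semigroup property gives
\[
v_\tau(t)-v_{2\tau}(t)=P_\tau\psi_\tau,\qquad \psi_\tau:=T_\tau\big(v(t+\tau)-v_\tau(t+\tau)\big)S_\tau .
\]
Summing over $\tau\in\bD$ proves \eqref{eq:decomp}.

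Next let $\omega_\tau(\theta)=P_\tau\psi_\tau(y+\theta(x-y))$. The error of the trapezoidal rule is
\[
\int_0^1\omega_\tau\,d\theta-\tfrac12\big(\omega_\tau(0)+\omega_\tau(1)\big)=\int_0^1\big(\tfrac12-\theta\big)\big(\omega_\tau'(\theta)-\omega_\tau'(0)\big)\,d\theta .
\]
The left side is $O(\sqrt\tau)$, and by \eqref{eq:holder} the right side is $O(\tau^{-\alpha/2}|x-y|^{1+\alpha})$. We use the first bound if $\sqrt\tau\le|x-y|$ and the second otherwise. Both resulting geometric sums are $O(|x-y|)$. Applying the sum of these errors to the vector $x-y$ gives \eqref{eq:trap}.

The continuity of $v$ follows from \eqref{eq:grad}, \eqref{eq:holder} and dominated convergence. If $f$ is smooth with compact support, \eqref{eq:ito} is It\^o's formula. A bounded continuous $f$ is a bounded pointwise limit of such functions. By \eqref{eq:grad}, the corresponding $u$ and $v$ also converge boundedly and pointwise, so \eqref{eq:ito} passes to the limit.
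\end{proof}

\subsection{A monotonicity inequality}

Put $q(a,c)=|a|^2+2\la a,c\ra-|c|^2$. The following lemma is the core of the paper.

\begin{lemma}\label{lem:mono}
Let the equation be regular. There are $\lambda=\lambda(K,\gamma)$ and a continuous $f$ with $|f|\le2K$ such that, with $u=R_\lambda f$, $v=\nabla u$ and
\[
Q(t,x,y)=q\big(B(x-y),\,u(t,x)-u(t,y)\big),
\]
one has $\|vB^{-1}\|\le1/4$ and
\begin{equation}\label{eq:compare}
\tfrac7{16}|B(x-y)|^2\le Q(t,x,y)\le\tfrac32|B(x-y)|^2 .
\end{equation}
Moreover, let $X$ solve \eqref{eq:spde}, and let $Y$ solve it with an additional bounded drift $r_t$, both with square integrable initial values. Put $\Sigma_t=v(t,X_t)\sigma(X_t)-v(t,Y_t)\sigma(Y_t)$. Then $Q_t=Q(t,X_t,Y_t)$ satisfies
\begin{equation}\label{eq:mono}
dQ_t\le\big(NQ_t+|r_t|^2-|X_t-Y_t|^2-\tfrac12\|\Sigma_t\|_2^2\big)\,dt+d\mathcal M_t
\end{equation}
with a martingale $\mathcal M$.
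\end{lemma}

\begin{proof}
\emph{The choice of $f$.} By \eqref{eq:small} we can fix $\lambda$ such that $M[f]:=(\nabla R_\lambda f)B^{-1}$ satisfies $\|M[f]\|\le\sup|f|/(8K)$ for all $f$. For an operator $M$ with $\|M\|\le1/4$ put
\[
G(M)=(I-M^*)^{-1}(I+M^*)=2(I-M^*)^{-1}-I .
\]
On this ball, $M+G(M)$ has norm at most $\frac14+\frac53<2$ and Lipschitz constant at most $1+2(4/3)^2<5$. Hence
\[
f\mapsto\big(M[f]+G(M[f])\big)Bb
\]
is a contraction, with constant $5/8$, of the set of continuous functions bounded by $2K$. Let $f$ be its fixed point, and put $M=M[f]=vB^{-1}$ and $g=f-vb$. Then $g=G(M)Bb$, so
\begin{equation}\label{eq:cayley}
|g|\le2K,\qquad Bb-g=-M^*(Bb+g).
\end{equation}
Since $\|M\|\le1/4$, we have $|u(t,x)-u(t,y)|\le\frac14|B(x-y)|$, which gives \eqref{eq:compare}.

\emph{It\^o's formula.} We drop the time argument and write
\[
\Delta=X-Y,\qquad D=B\Delta,\qquad U=u(X)-u(Y),\qquad\Theta=B(\sigma(X)-\sigma(Y)).
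\]
By \eqref{eq:ito},
\begin{align}
dD&=\big(-\Lambda D+Bb(X)-Bb(Y)-Br\big)\,dt+\Theta\,dW,\notag\\
dU&=\big((\Lambda+\lambda)U-g(X)+g(Y)-v(Y)r\big)\,dt+\Sigma\,dW.\label{eq:dU}
\end{align}
Furthermore,
\[
dQ=2\la D+U,dD\ra+2\la D-U,dU\ra+\big(\|\Theta\|_2^2+2\la\Theta,\Sigma\ra_2-\|\Sigma\|_2^2\big)\,dt .
\]
The stochastic integral is a martingale, because $\Theta$ and $\Sigma$ are bounded for a regular equation. The drift of $Q$ is the sum of
\begin{align*}
I_1&=-2\la D+U,\Lambda D\ra+2\la D-U,\Lambda U\ra=-2\la D,\Lambda D\ra-2\la U,\Lambda U\ra,\\
I_2&=2\lambda\la D-U,U\ra-2\la D+U,Br\ra-2\la D-U,v(Y)r\ra\le N|D|^2+|r|^2,\\
I_3&=\|\Theta\|_2^2+2\la\Theta,\Sigma\ra_2-\|\Sigma\|_2^2\le N|\Delta|^2-\tfrac34\|\Sigma\|_2^2,
\end{align*}
and $I_4=2\rho(X)-2\rho(Y)$, where
\[
\rho(z)=\la D,(Bb-g)(z)\ra+\la U,(Bb+g)(z)\ra .
\]
By \eqref{eq:cayley} and the identity $M(z)D=v(z)\Delta$,
\[
\rho(z)=\la U-v(z)\Delta,\ (Bb+g)(z)\ra .
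\]
For $z=X$ and for $z=Y$, \eqref{eq:trap} gives
\[
|U-v(z)\Delta|\le\tfrac12\|v(X)-v(Y)\|\,|\Delta|+N|\Delta|^2 .
\]
On the other hand, $v(X)-v(Y)=(\Sigma-M(Y)\Theta)\sigma^+(X)$, whose norm is at most $K\|\Sigma\|_2+N|\Delta|$. Consequently $I_4\le\frac14\|\Sigma\|_2^2+N|\Delta|^2$, and
\[
I_1+I_2+I_3+I_4\le-2\la D,\Lambda D\ra+N_0|\Delta|^2+|r|^2-\tfrac12\|\Sigma\|_2^2
\]
with $N_0=N_0(K,\gamma)$. As $2\gamma<1$, we have $(N_0+1)(1+s)^{2\gamma}\le2s+N$ for all $s\ge0$. Thus $(N_0+1)|\Delta|^2\le2\la D,\Lambda D\ra+N|D|^2$, and \eqref{eq:mono} follows from \eqref{eq:compare}.
\end{proof}

\subsection{One-step and quadrature bounds}

In this subsection $\gamma=0$ and $\ell=\ell(h)$. The first lemma says that a nearly centred perturbation stays nearly centred after $u$ is applied.

\begin{lemma}\label{lem:step}
In the setting of Lemma \ref{lem:resolvent}, fix $t$ and write $u=u(t)$, $v=v(t)$. Let $y_s$, $s\in[0,h]$, be the value at time $t_k+s$ of a solution of \eqref{eq:spde}. Let $\xi$ be a random vector with $|\E_k\xi|\le\delta h$ and $\E_k|\xi|^2\le\delta^2h$ for some $\delta>0$. Then
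\[
\big|\E_k\big(u(y_h+\xi)-u(y_h)\big)\big|\le N(\delta+\delta^2)h\ell .
\]
\end{lemma}

\begin{proof}
Let $w$ be the part of the sum \eqref{eq:decomp} with $\tau\ge h$; it has at most $2\ell$ terms. By \eqref{eq:grad} and \eqref{eq:HS}, for every unit vector $e$,
\begin{equation}\label{eq:w}
\|v-w\|\le N\sqrt h,\qquad\|w(x)-w(x')\|\le N\ell|x-x'|,\qquad\|\nabla(w^*e)\|_2\le N\ell .
\end{equation}
Hence
\[
u(y_h+\xi)-u(y_h)=w(y_h)\xi+O\big(\sqrt h|\xi|+\ell|\xi|^2\big),
\]
and the conditional mean of the remainder obeys the claimed bound.

We have $w^*e=\sum_{\tau\ge h}P_\tau\varphi_\tau$ with $\varphi_\tau=\psi_\tau^*e$. By It\^o's formula,
\[
P_\tau\varphi_\tau(y_h)-P_{\tau+h}\varphi_\tau(y_0)=\int_0^h\nabla P_{\tau+h-s}\varphi_\tau(y_s)\big(b(t_k+s,y_s)\,ds+\sigma(y_s)\,dW_{t_k+s}\big).
\]
By \eqref{eq:HS} the gradient here has Hilbert--Schmidt norm at most $N$, so the right side has conditional second moment at most $Nh$. Put $c=\sum_{\tau\ge h}P_{\tau+h}\varphi_\tau(y_0)$. Then $c$ is $\cF_{t_k}$-measurable, $|c|\le N$, and $\E_k|w(y_h)^*e-c|^2\le Nh\ell^2$. Therefore
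\[
|\la e,\E_k(w(y_h)\xi)\ra|\le|c|\,|\E_k\xi|+N\sqrt h\,\ell\,(\E_k|\xi|^2)^{1/2}\le N\delta h\ell .
\]
Letting $e$ run through a countable dense set of unit vectors completes the proof.
\end{proof}

\begin{lemma}\label{lem:quad}
Let $H=\R^d$ and $\Lambda=0$, assume \eqref{eq:ass}, and put $\bar P_hf(x)=\E f(x+\sigma(x)W_h)$. Let $f:\R^d\to\R^d$ be Borel with $|f|\le1$, and let $s\in[0,1]$, with the convention $1/0=\infty$. Then
\begin{equation}\label{eq:lip}
|P_sf(x)-P_sf(y)|\le Ns^{-1/2}|x-y| .
\end{equation}
If $0<h\le1/d$, then also
\begin{align}
|(\bar P_h-P_h)P_sf|&\le N\sqrt{dh}\,\min\{1,h\ell/s\},\label{eq:weak}\\
|(P_{s+r}-P_s)f|&\le N\sqrt d\,h\ell/s,\qquad 0\le r\le h .\label{eq:time}
\end{align}
\end{lemma}

\begin{proof}
These are bounds on total variation distances, so it suffices to prove them for $f\in C_c^\infty$. For such $f$ they are preserved under uniform approximation of $\sigma$ by its mollifications. We may therefore suppose that the equation is regular, with $b=0$.

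For $s>0$, the function $u=sP_sf$ equals $R_0\tilde f(0)$ with $\tilde f(r)=\one_{r<s}P_{s-r}f$. Put $\zeta_r=\sigma(x)W_r$ and
\[
\xi=x+\zeta_h-Z^x_h=\int_0^h\big(\sigma(x)-\sigma(Z^x_r)\big)\,dW_r .
\]
Then $\E\xi=0$ and $\E|\xi|^2\le K^4dh^2$. Lemma \ref{lem:step}, with $\delta=K^2\sqrt{dh}\le K^2$, gives
\begin{equation}\label{eq:weak2}
|(\bar P_h-P_h)u|\le N\sqrt{dh}\,h\ell .
\end{equation}
This is the second of the two bounds in \eqref{eq:weak}.

Let $a=\sigma\sigma^*$. With $w$ as in \eqref{eq:w},
\[
(\bar P_h-I)u(x)=\int_0^1\E\big[w(x+\theta\zeta_h)\zeta_h\big]\,d\theta+O(\sqrt d\,h).
\]
For a unit vector $e$, Gaussian integration by parts yields
\[
\E\la w(x+\theta\zeta_h)^*e,\zeta_h\ra=\theta h\,\E\operatorname{tr}\big(\nabla(w^*e)(x+\theta\zeta_h)\,a(x)\big)=O(\sqrt d\,h\ell),
\]
because $\|a\|_2\le K^2\sqrt d$. Together with \eqref{eq:weak2} this proves \eqref{eq:time} for $r=h$. The case $r<h$ follows, since $r\ell(r)$ is increasing.

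It remains to show that $|(\bar P_h-P_h)F|\le N\sqrt{dh}$ for scalar $F\in C_c^\infty$ with $|F|\le1$. Let $c_i(z)$ be the $i$th row of $a(x+z)-a(x)$. It\^o's formula for $P_{h-r}F(x+\zeta_r)$ and Gaussian integration by parts give
\begin{align*}
(P_h-\bar P_h)F(x)&=\frac12\int_0^h\sum_i\E\la c_i(\zeta_r),\nabla\partial_iP_{h-r}F(x+\zeta_r)\ra\,dr\\
&=\frac12\int_0^h\sum_i\E\big[V_i(r)\,\partial_iP_{h-r}F(x+\zeta_r)\big]\,dr ,
\end{align*}
where $V_i(r)=\la c_i(\zeta_r),(ra(x))^{-1}\zeta_r\ra-\operatorname{div}c_i(\zeta_r)$. Two further integrations by parts give the usual identity for a Gaussian divergence,
\[
\E V_i(r)^2=\E\la c_i,(ra(x))^{-1}c_i\ra(\zeta_r)+\E\operatorname{tr}\big((\nabla c_i)^2\big)(\zeta_r).
\]
As $a$ is $2K^2$-Lipschitz in the Hilbert--Schmidt norm, we obtain
\[
\sum_i\E V_i(r)^2\le Nr^{-1}\E|\zeta_r|^2+\sum_j\sup\|\partial_ja\|_2^2\le Nd .
\]
By \eqref{eq:grad}, $|\nabla P_{h-r}F|\le N(h-r)^{-1/2}$, and the Cauchy--Schwarz inequality gives the claim. Finally, \eqref{eq:lip} is contained in \eqref{eq:grad}.
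\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Write
\[
[\![V]\!]^2=\sup_t\E|BV_t|^2+\E\int_0^1|V_t|^2\,dt .
\]
Suppose first that $b$ is Lipschitz. Let $X$ solve \eqref{eq:spde}, and let $Y$ solve it with an additional bounded drift $r$. Then
\begin{equation}\label{eq:stab}
[\![X-Y]\!]^2\le N\,\E|B(X_0-Y_0)|^2+N\,\E\int_0^1|r_t|^2\,dt .
\end{equation}
For regular equations this follows from \eqref{eq:compare}, \eqref{eq:mono} and Gronwall's lemma. Lemma \ref{lem:approx} extends it to the others. The constant does not depend on the Lipschitz constant of $b$.

Now let $b$ be Borel, and let $X,X'$ be solutions driven by the same $W$. Define a finite measure on $[0,1]\times H$ by
\[
\nu(A)=\E\int_0^1\big(\one_A(t,X_t)+\one_A(t,X'_t)\big)\,dt .
\]
Bounded Lipschitz functions are dense in $L_2(\nu;H)$. Composing with the projection onto the ball of radius $K$, we find Lipschitz $b_j$ with $|b_j|\le K$ and $b_j\to b$ in $L_2(\nu;H)$. Let $X^j$ and $X'^{\,j}$ be the solutions with drift $b_j$ that start from $X_0$ and $X_0'$.

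The process $X$ solves the equation with drift $b_j$ and additional drift $r_t=(b-b_j)(t,X_t)$. Hence \eqref{eq:stab} gives $[\![X^j-X]\!]\to0$, and in the same way $[\![X'^{\,j}-X']\!]\to0$. With $r=0$ it gives
\[
[\![X^j-X'^{\,j}]\!]^2\le N\,\E|B(X_0-X_0')|^2 .
\]
Letting $j\to\infty$ proves the asserted estimate, and with it pathwise uniqueness.

Since $\sigma^+b$ is bounded, Girsanov's theorem turns the driftless solution into a weak solution with any prescribed initial law. Weak existence and pathwise uniqueness imply strong existence, by the Yamada--Watanabe theorem for mild solutions \cite{On}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:milstein}]
Here $B=I$, and we write $\ell=\ell(h)$.

\emph{Step 1: one step of a regular equation.} Suppose that the equation is regular and that $\delta\le1$. Take $u$ and $Q$ from Lemma \ref{lem:mono}. Fix $k$, and apply that lemma on $[t_k,t_{k+1}]$, with $r=0$, to $X$ and to the solution that starts from $Y_k$. We use the notation $\Delta_s,U_s,\Sigma_s$ from its proof, with the time $s\in[0,h]$ counted from $t_k$. Put
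\[
Q_k=Q(t_k,X_{t_k},Y_k),\qquad\mathcal D=\E_k\int_0^h\|\Sigma_s\|_2^2\,ds .
\]
By \eqref{eq:compare} and \eqref{eq:mono},
\begin{equation}\label{eq:m1}
\E_kq(\Delta_h,U_h)+\tfrac12\mathcal D\le(1+Nh)Q_k,\qquad\E_k|\Delta_s|^2\le N|\Delta_0|^2 .
\end{equation}
The mild form of the equation then gives
\begin{equation}\label{eq:m2}
\E_k|\Delta_h-S_h\Delta_0|^2\le N(h^2+h|\Delta_0|^2).
\end{equation}
By \eqref{eq:dU}, $T_hU_h=U_0+O(h)+\int_0^hT_s\Sigma_s\,dW_{t_k+s}$. Moreover, $\|(I-T_h)T_r\|\le\min\{1,h/r\}$, so the definition of $R_\lambda$ yields $|(I-T_h)u|\le2Kh\ell$. Thus
\begin{equation}\label{eq:m3}
\E_k|U_h-U_0|^2\le N(h^2\ell^2+\mathcal D).
\end{equation}

Let $y=\Phi_k(Y_k)$, $\xi=\xi_k$ and $\eta=u(t_{k+1},y+\xi)-u(t_{k+1},y)$. Then $|\eta|\le|\xi|/4$, and $|\E_k\eta|\le N\delta h\ell$ by Lemma \ref{lem:step}. Since $q$ is a quadratic form,
\[
Q(t_{k+1},X_{t_{k+1}},y+\xi)=q(\Delta_h,U_h)-2\la\Delta_h+U_h,\xi\ra-2\la\Delta_h-U_h,\eta\ra+q(\xi,\eta).
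\]
In the two inner products we replace $\Delta_h$ and $U_h$ by the $\cF_{t_k}$-measurable vectors $S_h\Delta_0$ and $U_0$. By \eqref{eq:local} and \eqref{eq:m1}--\eqref{eq:m3}, the conditional mean of the right side is at most
\[
(1+Nh)Q_k-\tfrac12\mathcal D+N|\Delta_0|\,\delta h\ell+N\delta\sqrt h\,\big(h\ell+\sqrt h\,|\Delta_0|+\sqrt{\mathcal D}\big)+N\delta^2h .
\]
Young's inequality, \eqref{eq:compare} and $\sqrt h\le\delta$ now give
\begin{equation}\label{eq:m4}
\E_kQ\big(t_{k+1},X_{t_{k+1}},\Phi_k(Y_k)+\xi_k\big)\le(1+Nh)Q_k+N\delta^2\ell^2h .
\end{equation}

If $\delta>1$, we take $u=0$ instead, so that $Q=|x-y|^2$ and $U$, $\eta$, $\mathcal D$ vanish. Since $b$ is bounded, It\^o's formula gives both bounds in \eqref{eq:m1} with an extra term $Nh$. The same computation leads to \eqref{eq:m4}.

\emph{Step 2: summation.} To prepare for a passage to the limit, suppose more generally that $Y_{k+1}=\Phi_k(Y_k)+\xi_k+\eps_k$, with $\xi_k$ as in \eqref{eq:local} and $\eps_k$ square integrable. Expanding $q$ as above shows that
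\[
Q(t,x,y+z)\le(1+h)Q(t,x,y)+Nh^{-1}|z|^2 .
\]
Iterating \eqref{eq:m4}, we obtain for regular equations
\begin{equation}\label{eq:m5}
\max_k\E|X_{t_k}-Y_k|^2\le N\Big(\E|X_0-Y_0|^2+\delta^2\ell^2+h^{-1}\sum_k\E|\eps_k|^2\Big).
\end{equation}

\emph{Step 3: the general case.} Consider $X$ together with the finitely many solutions on $[t_k,t_{k+1}]$ that start from $Y_k$. As in the proof of Theorem \ref{thm:wp}, with $\nu$ the sum of their occupation measures, they are all limits in the norm $\sup_t(\E|\cdot|^2)^{1/2}$ of solutions with a common sequence of Lipschitz drifts. By Lemma \ref{lem:approx}, they are then limits of the solutions of a sequence of regular equations on spaces $H_m$, $m\to\infty$, with projected initial values. Let $\hat\Phi_k$ be the solution maps of one of these equations. We have
\[
\pi_mY_{k+1}=\hat\Phi_k(\pi_mY_k)+\pi_m\xi_k+\eps_k,\qquad\eps_k=\pi_m\Phi_k(Y_k)-\hat\Phi_k(\pi_mY_k).
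\]
The vectors $\pi_m\xi_k$ satisfy \eqref{eq:local}, and $\eps_k\to0$ in $L_2$ along the sequence. Passing to the limit in \eqref{eq:m5} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rand}]
Since $\sigma$ is constant, \eqref{eq:assH} holds with $\gamma=0$. Use the filtration generated by $X_0$, $W$ and the $\theta_k$, with $\theta_k$ revealed at time $t_{k+1}$. Let $y_s$ be the value at time $t_k+s$ of the solution started from $Y_k$. Then
\[
\xi_k=hS_{h-\theta_k}b\big(t_k+\theta_k,O_k(\theta_k)\big)-\int_0^hS_{h-s}b(t_k+s,y_s)\,ds ,
\]
so $|\xi_k|\le2Kh$. Averaging over $\theta_k$ and using \eqref{eq:girsanov},
\[
\E_k\xi_k=\int_0^hS_{h-s}\E_k\big[b(t_k+s,O_k(s))-b(t_k+s,y_s)\big]\,ds=O(h^{3/2}).
\]
Theorem \ref{thm:milstein} applies with $\delta=N\sqrt h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
The local errors of \eqref{eq:euler} are not nearly centred. We centre them by the classical device of adding a corrector that solves a discrete Poisson equation.

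\emph{The corrector.} Let $h\le1$ be a multiple of $1/n$, and write $\ell=\ell(h)$ and $\kappa=\kappa_n$. Define
\[
\phi_k=\int_0^{t_{k_*}-t_k}(P_{\kappa(s)}-P_s)b\,ds,\qquad Y_k=X^n_{t_k}+\phi_k(X^n_{t_k}).
\]
Since $\kappa(s+h)=\kappa(s)+h$, we have
\begin{equation}\label{eq:poisson}
\phi_k=\int_0^h(P_{\kappa(s)}-P_s)b\,ds+P_h\phi_{k+1}.
\end{equation}
Fix $k$. Let $z_s=X^n_{t_k+s}$, and let $y_s$ be the value at time $t_k+s$ of the solution of \eqref{eq:sde} started from $Y_k$. The local error of $(Y_k)$ is
\[
\xi_k=\Gamma-\phi_k(z_0)-\int_0^hb(y_s)\,ds+\Xi ,
\]
where
\[
\Gamma=\int_0^hb(z_{\kappa(s)})\,ds+\phi_{k+1}(z_h),\qquad\Xi=\int_0^h\big(\sigma(z_{\kappa(s)})-\sigma(y_s)\big)\,dW_{t_k+s}.
\]
In each of the cases (a) and (b) we shall choose $h$ and $\eps\ge h$ such that, for all $k$,
\begin{gather}
|\phi_k|\le N\eps,\qquad\E_k|\Xi|^2\le N\eps^2,\label{eq:c1}\\
\E_k\Gamma=\int_0^hP_{\kappa(s)}b(z_0)\,ds+P_h\phi_{k+1}(z_0)+O(\eps\sqrt h).\label{eq:c2}
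\end{gather}
Suppose that this has been done. Then $\E_k|\xi_k|^2\le N\eps^2$. By \eqref{eq:girsanov} and \eqref{eq:lip},
\[
\E_kb(y_s)=P_sb(Y_k)+O(\sqrt h)=P_sb(z_0)+O\big(\sqrt h+\eps s^{-1/2}\big).
\]
Together with \eqref{eq:poisson} and \eqref{eq:c2}, this gives $\E_k\xi_k=O(\eps\sqrt h)$. Theorem \ref{thm:milstein} applies with $\delta=N\eps/\sqrt h$. Since $|Y_k-X^n_{t_k}|\le N\eps$, we conclude that
\begin{equation}\label{eq:c3}
\max_k\E|X_{t_k}-X^n_{t_k}|^2\le N\eps^2h^{-1}\ell^2 .
\end{equation}

\emph{Proof of} (a). The boundedness of $b$ and Gronwall's lemma give $\E|X_t-X_t^n|^2\le N(1+d/n)$, so we may assume $d\le n$. Take $h=1/n$ and $\eps=\sqrt d\,h\ell^2$. For $s\ge h$ we have $\kappa(s)\ge s/2$. Hence \eqref{eq:time} and \eqref{eq:weak} yield
\begin{align*}
|\phi_k|&\le2Kh+N\sqrt d\,h\ell\int_h^1\frac{ds}s\le N\eps,\\
|(\bar P_h-P_h)\phi_{k+1}|&\le N\sqrt{dh}\,\Big(h+h\ell\int_h^1\frac{ds}s\Big)\le N\eps\sqrt h .
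\end{align*}
On $[0,h)$ we have $\kappa(s)=0$ and $\E_k|z_0-y_s|^2\le N(\eps^2+dh)$. As $dh^2\le\eps^2$, this proves \eqref{eq:c1}. Applying \eqref{eq:girsanov} with the frozen coefficient $\sigma(z_0)$, we get
\[
\E_k\phi_{k+1}(z_h)=\bar P_h\phi_{k+1}(z_0)+O(\eps\sqrt h),
\]
and \eqref{eq:c2} follows. The right side of \eqref{eq:c3} is now $Ndh\ell^6$. Between grid points, both $X$ and $X^n$ have mean square increments at most $Ndh$. This proves (a).

\emph{Proof of} (b). Take $h=\lceil\sqrt d\,\rceil/n$ and $\eps=h\ell$. Here $\Xi=0$, and $P_t$ is the heat semigroup, so that
\[
|\partial_tP_tb(x)|=\Big|\E\Big[b(x+W_t)\frac{|W_t|^2-td}{2t^2}\Big]\Big|\le\frac{K\sqrt d}{t}.
\]
Therefore
\[
|\phi_k|\le2Kh+\frac{2K\sqrt d}n\int_h^1\frac{ds}s\le N\eps ,
\]
which is \eqref{eq:c1}. The process $z$ is a Wiener process with a drift bounded by $K$, and $\Gamma$ is a functional of $z$ bounded by $N\eps$. Thus \eqref{eq:c2} is an instance of \eqref{eq:girsanov}. The right side of \eqref{eq:c3} is now $Nh\ell^4$, and $X-X^n$ changes by at most $2Kh$ over any interval of length $h$. This proves (b).

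\emph{Proof of} (c). Let
\[
J=\min\Big\{n,\Big\lfloor\frac{\sqrt{d-1}}{32}\Big\rfloor+1\Big\},\qquad A=\bigcup_{j=0}^{J-1}\Big[\frac{j-1/8}n,\frac{j+1/8}n\Big],
\]
and
\[
b(x)=\one_A\Big(\frac{x_2^2+\dots+x_d^2}{d-1}\Big)e_1 .
\]
The last $d-1$ coordinates of both $X$ and $X^n$ are those of $W$. Let $(d-1)\chi$ be a chi-squared variable with $d-1$ degrees of freedom. Then
\[
\E\la X_1^n-X_1,e_1\ra=\frac1n\sum_{j=0}^{n-1}\bP(j\chi/n\in A)-\E\int_0^1\one_A(s\chi)\,ds .
\]
For $j<J$, Chebyshev's inequality gives $\bP(j|\chi-1|>1/8)\le128j^2/(d-1)\le1/8$. So the first term is at least $7J/(8n)$. The second is at most
\[
|A|\,\E\chi^{-1}=\frac J{4n}\cdot\frac{d-1}{d-3}\le\frac J{2n}.
\]
Their difference is at least $3J/(8n)\ge\frac1{100}\min\{1,\sqrt d/n\}$.
\end{proof}

\appendix
\section{Two standard lemmas}

Both proofs use the bound $\|S_tB^{-1}\|\le Nt^{-\gamma}$ for $t\in(0,2]$ and the singular Gronwall lemma \cite[Section 7.1]{He}. The latter states that if $\beta\in[0,1)$ and a bounded function $\mu\ge0$ satisfies
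\[
\mu(t)\le ct^{-\beta}+C\int_0^t(t-s)^{-2\gamma}\mu(s)\,ds,\qquad t\in(0,2],
\]
then $\mu(t)\le C'ct^{-\beta}$, where $C'$ depends only on $C$, $\beta$ and $\gamma$.

\begin{proof}[Proof of Lemma \ref{lem:approx}]
On $H_m$, the map $\pi_m\sigma$ is bounded and Lipschitz in the Hilbert--Schmidt norm. Let $\sigma_m$ be a mollification of it with $\|\sigma_m-\pi_m\sigma\|_2\le1/(2Km)$. Then \eqref{eq:assH} holds with $2K$. Put $\mu_m(t)=\E|Y_t^m-\pi_mY_t|^2$. The mild equations give
\[
\mu_m(t)\le C\int_0^t(t-s)^{-2\gamma}\big(\mu_m(s)+\E|(I-\pi_m)Y_s|^2+m^{-2}\big)\,ds ,
\]
where $C$ depends on $K$, $\gamma$ and the Lipschitz constant of $b$, but not on $m$. As $Y$ is continuous in mean square, Dini's theorem shows that $\sup_s\E|(I-\pi_m)Y_s|^2\to0$. The singular Gronwall lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:semigroup}]
We have
\[
J_tz=S_tz+\int_0^tS_{t-s}\nabla\sigma(Z_s)[J_sz]\,dW_s,\qquad\|B\nabla\sigma(x)[z]\|_2\le K|z| .
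\]
Hence $\mu(t)=\E|J_tz|^2$ satisfies $\mu(t)\le|S_tz|^2+N\int_0^t(t-s)^{-2\gamma}\mu(s)\,ds$, and so
\[
\mu(t)\le N\min\{|z|^2,\ t^{-2\gamma}|Bz|^2\}.
\]
Inserting the first of these bounds into the stochastic integral gives \eqref{eq:J}, and also
\begin{equation}\label{eq:J2}
\E|(J_t-S_t)z|^2\le Nt^{2\alpha}|z|^2 .
\end{equation}
The Bismut--Elworthy--Li formula \cite{EL} states that
\[
\nabla P_tf(x)z=\E\Big[f(Z_t)\,\frac1t\int_0^t\la\sigma^+(Z_s)J_sz,dW_s\ra\Big].
\]
With the Cauchy--Schwarz inequality and the bounds on $\mu$, it gives \eqref{eq:grad}.

For \eqref{eq:holder}, let $\sup|f|=|z|=1$ and $\varrho=|x-y|/\sqrt t>0$. If $\varrho\ge1$, the claim follows from \eqref{eq:grad}. Otherwise put $s=\varrho t/2$ and $F=(\nabla P_{t-s}f)S_sz$, so that $|F|\le Nt^{-1/2}$. By \eqref{eq:J2},
\[
\nabla P_tf(x)z=\E\big[\nabla P_{t-s}f(Z^x_s)J_sz\big]=P_sF(x)+O(t^{-1/2}s^\alpha).
\]
The same holds at $y$, and \eqref{eq:grad} gives
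\[
|P_sF(x)-P_sF(y)|\le N(st)^{-1/2}|x-y|\le Nt^{-1/2}\varrho^{1/2}.
\]
Since $s\le\varrho<1$ and $\alpha\le1/2$, both contributions are $O(t^{-1/2}\varrho^\alpha)$.
\end{proof}

\end{document}
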